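\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[all]{xy}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\refl}{ref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\lo}{\otimes^{\mathrm{L}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ta}{\widetilde{\alpha}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
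\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Qs}[Thm]{Question}
\numberwithin{equation}{section}

\title{Reflexive modules and the existence of non-commutative resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study when a normal domain has a non-commutative resolution, that is, a faithful module whose endomorphism ring has finite global dimension. Let $X$ be a smooth complex projective variety. We prove that some cone over $X$ has one if and only if the class of the diagonal in $K_0(X\times X)$ is a sum of exterior products, and that in this case every sufficiently ample cone has one given by a reflexive module. We also prove that an isolated complete intersection singularity of positive even dimension has a non-commutative resolution if and only if it is a simple hypersurface singularity.
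\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $R$ be a commutative Noetherian normal domain. Following \cite{DITV}, a {\it non-commutative resolution} (NCR) of $R$ is a ring
\[ \La=\End_R(M) \]
of finite global dimension, where $M$ is a finitely generated faithful $R$-module. We call it {\it reflexive} if $M$ is reflexive.

Reflexive NCRs have a natural meaning in the Morita theory of reflexive modules. By \cite[Proposition 2.4]{IR} and \cite[Theorem 6.3]{Ha}, the Noetherian rings $\La$ with $\refl\La\simeq\refl R$ are exactly the endomorphism rings of non-zero reflexive $R$-modules, and all of them satisfy the two-sided $(2,2)$-condition. Thus $R$ has a reflexive NCR precisely when the quasi-abelian category $\refl R$ comes from a ring of finite global dimension.

This paper is about the basic question of which rings have an NCR \cite[Question 1.2]{DITV}. For complete normal surface singularities over $\C$ the answer is the rational ones \cite[Corollary 3.3]{DITV}. In higher dimension there are necessary conditions, such as finite generation of the class group of a local ring \cite{DITV}, and rationality in the crepant case \cite{SV} and for certain graded rings \cite{DITV}. There are also constructions, which start from much more special data: finite Cohen--Macaulay type \cite{Le}, a quotient by a reductive group \cite{SpV}, or a tilting bundle \cite{VdB,HN}.

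Our main result is a necessary and sufficient condition for cones, in every dimension. Let $X$ be a smooth connected complex projective variety of positive dimension. For an ample line bundle $L$ on $X$ put
\[ R(X,L)=\bigoplus_{m\geq0}H^0(X,L^m). \]
We say that $X$ has {\it decomposable diagonal} if $[\OO_\Delta]$ lies in the image of $K_0(X)\otimes_\Z K_0(X)\to K_0(X\times X)$. A statement holds for {\it sufficiently ample} $L$ if there is an ample $L_0$ such that it holds whenever $L\otimes L_0^{-1}$ is nef.
\begin{Thm}[=Theorem \ref{cone}]\label{icone}
The following are equivalent.
\begin{enumerate}
\item[(i)] For some ample $L$, the ring $R(X,L)$ has an NCR.
\item[(ii)] For some ample $L$, the completion of $R(X,L)$ at the vertex has an NCR.
\item[(iii)] For all sufficiently ample $L$, the ring $R(X,L)$ has a reflexive NCR.
\item[(iv)] $X$ has decomposable diagonal.
\end{enumerate}
\end{Thm}
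No grading or depth condition is imposed on the module in (i) and (ii). Condition (iv) holds for every variety paved by affine spaces. For a surface it means that $\CH_0(X)=\Z$ and $\Pic X$ is torsion-free. Hence sufficiently ample cones over the Barlow surface, which is of general type, have reflexive NCRs. Those over an Enriques surface have rational singularities but no NCR.

The existence part rests on the following substitute for tilting bundles.
\begin{Thm}[=Theorem \ref{bundle}]\label{ibundle}
The variety $X$ has decomposable diagonal if and only if there is a vector bundle $E$ such that $A=\End_X(E)$ has finite global dimension and $\RHom_X(E,-)\colon D^b(\mathrm{coh}\,X)\to D^b(\mathrm{mod}\,A)$ is fully faithful.
\end{Thm}
The closest earlier result is due to Efimov \cite{Ef}, who used a decomposition of the diagonal class to embed $D^b(\mathrm{coh}\,X)$ into a category with a full exceptional collection. That category is abstract, and its generators project to complexes on $X$. The point of Theorem \ref{ibundle} is that one can use a vector bundle together with its whole, underived, endomorphism algebra. This is what produces a ring of the form $\End_R(M)$.

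\medskip
Some positivity of $L$ is needed in Theorem \ref{icone}(iii), because there is a second obstruction, which comes from differential forms (Theorem \ref{forms}). This obstruction applies to arbitrary normal singularities. For local complete intersections it can be expressed by the $k$-rational singularities of Friedman and Laza \cite{FL}.
\begin{Thm}[=Theorem \ref{lci}]
Let $Z$ be a normal complex variety which is a local complete intersection, and suppose that $\widehat\OO_{Z,z}$ has an NCR. Then $Z$ is $k$-rational near $z$ if and only if its singular locus has codimension at least $2k+2$ near $z$.
\end{Thm}
This gives a second class of rings for which the existence question has a complete answer. Dao \cite{Da} had shown that isolated hypersurface singularities of even dimension at least $4$ have no {\it crepant} NCR.
\begin{Thm}[=Theorem \ref{ADE}]
Let $R=\C[[x_1,\ldots,x_n]]/(f_1,\ldots,f_r)$ be a non-regular isolated complete intersection singularity of even dimension $d\geq2$. Then $R$ has an NCR if and only if it is a simple hypersurface singularity.
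\end{Thm}
We do not determine exactly which $L$ give an NCR, nor which odd-dimensional hypersurfaces have one; see Question \ref{open}.

\section{Frames}
We work over $\C$ and write $D=\Hom_\C(-,\C)$. Modules are right modules unless stated otherwise. We fix $X$ as above and put $\D=D^b(\mathrm{coh}\,X)$. The derived dual on $X$ is $(-)^\vee$, and $G^\perp=\{x\in\D\mid\RHom_X(G,x)=0\}$. Functors between derived categories are always given by kernels (complexes of bimodules), and natural transformations by morphisms of kernels. In particular we can take cones of natural transformations, and a functor between smooth and proper categories has both adjoints.

\begin{Def}
A {\it frame} is a pair $(A,T)$, where $A$ is a finite dimensional algebra of finite global dimension and $T$ is a complex of left $A\otimes\OO_X$-modules which is perfect over $\OO_X$. It gives an adjoint pair
\[ T^\ast=-\lo_AT\colon\per A\rightleftarrows\D\colon T_\ast=\RHom_X(T,-). \]
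The {\it defect} of the frame is the cone $\delta_T\colon\D\to\D$ of the counit $T^\ast T_\ast\to1$. The frame is {\it resolving} if $\delta_T=0$, that is, if $T_\ast$ is fully faithful. It is {\it faithful} (resp.\ {\it full}) if $T$ is a vector bundle and $A\to\End_X(T)$ is injective (resp.\ bijective).
\end{Def}
Shifting $T$ does not change $\delta_T$. The bundle in Theorem \ref{ibundle} is a full resolving frame.

\subsection{Gluing}
The next lemma is a form of the gluing of dg categories (see \cite{Or}) which stays within ordinary algebras.
\begin{Lem}\label{glue}
Let $A_1,A_2$ be finite dimensional algebras of finite global dimension, and let $H=(H_m\to\cdots\to H_0)$ be a complex of finite dimensional $(A_2,A_1)$-bimodules in degrees $-m,\ldots,0$. There is an algebra $A$ with the following properties. Any frames $(A_1,T_1)$, $(A_2,T_2)$ and any morphism $\mu\colon H\lo_{A_1}T_1\to T_2$ in $D(A_2\otimes\OO_X)$ give a frame $(A,T)$ with $T\simeq T_1\oplus T_2$ in $\D$. If $(A,S)$ is another frame obtained in this way, there is a homotopy push-out square, functorial in $x\in\D$,
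\begin{equation}\label{square}
\xymatrix{
T_{2\ast}x\lo_{A_2}H\lo_{A_1}S_1\ar[r]\ar[d]&S_2^\ast T_{2\ast}x\ar[d]\\
S_1^\ast T_{1\ast}x\ar[r]&S^\ast T_\ast x.}
\end{equation}
Its left map comes from the map $\mu_x\colon T_{2\ast}x\lo_{A_2}H\to T_{1\ast}x$ induced by $\mu$. For $S=T$ the square is compatible with the counits. If $m=0$, then $A=\left(\begin{smallmatrix}A_1&0\\H&A_2\end{smallmatrix}\right)$.
\end{Lem}
\begin{proof}
Consider first the dg algebra $\Gamma=\left(\begin{smallmatrix}A_1&0\\H&A_2\end{smallmatrix}\right)$ with its idempotents $e_1,e_2$. After resolving $H$ and $T_2$ so that $\mu$ becomes a chain map, $T_1\oplus T_2$ defines an object of $D(\Gamma\otimes\OO_X)$. Every dg $\Gamma$-module $V$ is the homotopy push-out of
\[ Ve_1\lo_{A_1}e_1\Gamma\longleftarrow Ve_2\lo_{A_2}H\lo_{A_1}e_1\Gamma\longrightarrow Ve_2\lo_{A_2}e_2\Gamma, \]
as one sees by multiplying by $e_1$ and $e_2$. Taking $V=\RHom_X(T_1\oplus T_2,x)$ gives the assertions with $\Gamma$ in place of $A$.

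It remains to find a finite dimensional algebra $A$ of finite global dimension and a functor $q\colon\per A\to\per\Gamma$ with $q(A)\simeq\Gamma$ whose right adjoint is fully faithful. Indeed, composing $S^\ast$ and $T^\ast$ with $q$ changes neither $S^\ast T_\ast$ nor the counit.

Let $C$ be the algebra of the quiver $m\to\cdots\to0$ with radical square zero. Then $H^\sharp=\bigoplus_jH_j$ is a $(C\otimes A_2,A_1)$-bimodule, with the arrows acting by the differential. Put $A=\left(\begin{smallmatrix}A_1&0\\H^\sharp&C\otimes A_2\end{smallmatrix}\right)$, which has finite global dimension. Write $A=P\oplus Q_0\oplus\cdots\oplus Q_m$, where $P$ corresponds to $A_1$ and $Q_j$ to the vertex $j$. Let $Q$ be the complex $Q_m\to\cdots\to Q_0$. Then
\[ \Hom_A(Q_j,P)=0,\quad \RHom_A(P,Q)=H,\quad \RHom_A(Q_0,Q)=A_2,\quad \RHom_A(Q_j,Q)=0\ \ (j\geq1). \]
Hence the natural map from $\Gamma$ to the dg endomorphism algebra of $P\oplus Q$ is a quasi-isomorphism. It identifies $\per\Gamma$ with the right orthogonal of $Q_1,\ldots,Q_m$ in $\per A$. The left adjoint $q$ of the inclusion sends $P$ to $P$, $Q_0$ to $Q$, and the other $Q_j$ to $0$, as required.
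\end{proof}

\subsection{Concatenation and reflection}
We single out two instances of gluing. Suppose that $\RHom_X(T_1,T_2)$ has no cohomology in positive degrees. The {\it concatenation} of $(A_1,T_1)$ and $(A_2,T_2)$ is their gluing along $H=\RHom_X(T_1,T_2)$, with $\mu$ the counit. If both frames are full and $\Hom_X(T_2,T_1)=0$, then the concatenation is full.
\begin{Lem}\label{concat}
The concatenation $T$ satisfies $\delta_T\simeq\delta_{T_1}\circ\delta_{T_2}$.
\end{Lem}
\begin{proof}
Put $\Phi_i=T_i^\ast T_{i\ast}$. The upper left corner of \eqref{square} is $\Phi_1\Phi_2x$. Thus $\delta_Tx$ is the total cone of the square of counits with corners $\Phi_1\Phi_2x$, $\Phi_1x$, $\Phi_2x$ and $x$, which is $\delta_{T_1}\delta_{T_2}x$.
\end{proof}

Next let $(A,T)$ be a frame, $G$ a line bundle, $P$ a finite dimensional $A$-module, and $P\to T_\ast G$ a morphism in $\per A$. It corresponds to a morphism $T\to DP\otimes G$ in $D(A\otimes\OO_X)$, which we complete to a triangle
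\begin{equation}\label{tri}
T\longrightarrow DP\otimes G\xrightarrow{\ \mu\ }T'\longrightarrow T[1].
\end{equation}
The {\it reflection} of $(A,T)$ at $(G,P)$ is the gluing of $(\C,G)$ and $(A,T')$ along $H=DP$ and $\mu$. It is the frame $(\widetilde A,\widetilde T)$ with $\widetilde A=\left(\begin{smallmatrix}\C&0\\DP&A\end{smallmatrix}\right)$ and $\widetilde T=G\oplus T'$.
\begin{Lem}\label{reflect}
\begin{enumerate}
\item We have $\delta_{\widetilde T}x\simeq\delta_Tx$ for all $x\in G^\perp$.
\item Suppose that $(A,T)$ is faithful and $\Ext^i_X(G,T)=0$ for $i=0,1$. Suppose also that $P$ is a submodule of $\Hom_X(T,G)$ which generates the bundle $T^\vee\otimes G$, and that
\[ \{\varphi\in\End_X(T)\mid P\varphi\subset P\}=A. \]
Then the reflection is full.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Restriction along $\widetilde A\to A$ is a fully faithful functor $j\colon\per A\to\per\widetilde A$, whose image consists of the objects killed by $e_1$. Let $j^!$ be its right adjoint. Since $jA=\cone(DP\otimes e_1\widetilde A\to e_2\widetilde A)$, we have $\widetilde T^\ast j\simeq(T[1])^\ast$ by \eqref{tri}. The counit of $T[1]$ is therefore the composite
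\[ \widetilde T^\ast jj^!\widetilde T_\ast x\to\widetilde T^\ast\widetilde T_\ast x\to x. \]
If $x\in G^\perp$, then $\widetilde T_\ast x$ lies in the image of $j$, so the first map is an isomorphism.

(2) As $P$ generates $T^\vee\otimes G$, the triangle \eqref{tri} is a short exact sequence of vector bundles. It gives $\Hom_X(G,T')=DP$, and it identifies $\Hom_X(T',G)$ with the kernel of $P\to\Hom_X(T,G)$, which is $0$.

An endomorphism $\psi$ of $T'$ acts on $DP=\Hom_X(G,T')$. So it lifts to $DP\otimes G$ and restricts to some $\varphi\in\End_X(T)$. The transpose of its action on $DP$ is $v\mapsto v\varphi$. Thus $P\varphi\subset P$, so $\varphi\in A$ and $\psi$ is the action of $\varphi$. The map $\psi\mapsto\varphi$ is therefore inverse to $A\to\End_X(T')$.
\end{proof}

\section{Resolving bundles}
The aim of this section is the following result.
\begin{Thm}\label{bundle}
The variety $X$ has decomposable diagonal if and only if it has a full resolving frame.
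\end{Thm}
The `if' part is immediate. The kernel $T^\vee\boxtimes^{\mathrm{L}}_AT$ of $T^\ast T_\ast$ is $\OO_\Delta$, so a finite projective resolution of the bimodule $A$ gives a finite resolution of $\OO_\Delta$ by sums of exterior products.

For the rest of this section we assume that $[\OO_\Delta]=\sum_iu_i\boxtimes s_i$ with $u_i,s_i\in K_0(X)$. Letting this class act on $H^\ast(X,\mathbb{Q})$, we see that the cohomology is spanned by the Chern characters of the $s_i$. In particular $H^{>0}(X,\OO_X)=0$, so
\begin{equation}\label{exc}
\RHom_X(G,G)=\C\quad\text{for every line bundle }G.
\end{equation}
We first construct a resolving frame, then turn it into a vector bundle, and finally make it full.

\subsection{A resolving frame}
Proposition \ref{embed} below is Efimov's embedding theorem \cite{Ef}, with an algebra in place of an exceptional collection. We include a proof in the form that we need.
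\begin{Lem}\label{retract}
There are frames $(B,T)$ and $(B,S)$ with $S^\ast T_\ast\simeq1$.
\end{Lem}
\begin{proof}
Let $\mathcal{S}$ be the smallest strictly full triangulated subcategory of $D^b(\mathrm{coh}\,X\times X)$ containing all exterior products. It contains all powers of an ample line bundle, so every object is a direct summand of an object of $\mathcal{S}$. By Thomason's theorem \cite[Theorem 2.1]{Th}, an object lies in $\mathcal{S}$ as soon as its class lies in the image of $K_0(\mathcal{S})$. Hence $\OO_\Delta\in\mathcal{S}$. This means that $\OO_\Delta$ is obtained from $0$ by finitely many steps of the form $F\mapsto\cone(\varphi\colon t^\vee\boxtimes s\to F)$ with $s,t\in\D$.

It is enough to show that such a step preserves the property of being the kernel of some $S^\ast T_\ast$. So let $F$ be the kernel of $S_1^\ast T_{1\ast}$, and put $H=T_{1\ast}t$. Shifting $s$ and $t$ simultaneously, we may assume that $H$ lies in degrees $\leq0$. By adjunction, $\varphi$ corresponds to a morphism $\psi\colon s\to S_1^\ast H$, and as a natural transformation it is the composite
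\[ \RHom_X(t,x)\otimes s\xrightarrow{1\otimes\psi}\RHom_X(t,x)\otimes S_1^\ast H\longrightarrow S_1^\ast T_{1\ast}x. \]
Apply Lemma \ref{glue} to $H$ and $A_2=\C$, once with $T_2=t$ and the counit $T_1^\ast H\to t$, and once with $S_2=\cone\psi$ and the canonical map $S_1^\ast H\to S_2$. By \eqref{square}, the kernel of $S^\ast T_\ast$ is $\cone\varphi$.
\end{proof}

\begin{Prop}\label{embed}
There is a resolving frame.
\end{Prop}
\begin{proof}
Take frames as in Lemma \ref{retract}, put $f=T_\ast$ and $g=S^\ast$, and identify $gf$ with $1$. Let $\ell$ be the left adjoint of $g$, with counit $\varepsilon\colon\ell g\to1$, and put $\nu=\varepsilon f\colon\ell\to f$. Define an endofunctor of $\per B$ by
\[ \chi=\cone\big((\varepsilon,-\nu g)\colon\ell g\to1\oplus fg\big). \]
Then $\chi f$ is the cone of $(\nu,-\nu)\colon\ell\to f\oplus f$. So the sum map $f\oplus f\to f$ extends to a transformation $\mu\colon\chi f\to f$.

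Write $\chi=-\lo_BH$. The transformation $\mu$ is a morphism of kernels $T^\vee\lo_BH\to T^\vee$, or equivalently a morphism $H\lo_BT\to T$. Glue $(B,T)$ and $(B,T[i])$ along $H[i]$, where $i$ is so large that $H[i]$ lies in degrees $\leq0$. We show that the resulting frame $(A,E)$ is resolving.

Fix $x,y\in\D$ and consider the graded spaces $W=\Hom^\bullet(x,y)$ and $V=\Hom^\bullet(fx,fy)$. We have maps $f\colon W\to V$ and $g\colon V\to W$ with $gf=1$; put $e=fg$. Applying $\Hom^\bullet(-,y)$ to \eqref{square}, in which the shifts cancel, gives a long exact sequence
\[ \cdots\to\Hom^\bullet_A(E_\ast x,E_\ast y)\to V\oplus V\xrightarrow{\ \theta\ }\Hom^\bullet(\chi fx,fy)\to\cdots, \]
where $\theta(a_1,a_2)=a_1\mu_x-\mu_y\chi(a_2)$. The definition of $\chi$ gives a second long exact sequence
\[ \cdots\to\Hom^\bullet(\chi fx,fy)\to V\oplus V\to\Hom^\bullet(\ell x,fy)=W\to\cdots. \]
Its last map $(u,v)\mapsto gu-gv$ is surjective. Hence $\Hom^\bullet(\chi fx,fy)=\{(u,v)\in V\oplus V\mid eu=ev\}$, and under this identification
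\[ \theta(a_1,a_2)=(a_1-a_2,\ a_1-ea_2). \]
If $eu=ev$, then $\theta(v,v-u)=(u,v)$, so $\theta$ is surjective. Its kernel is the diagonal copy of $eV=fW$. Therefore $W\to\Hom^\bullet_A(E_\ast x,E_\ast y)$ is bijective.
\end{proof}

\subsection{From complexes to vector bundles}
\begin{Prop}\label{vect}
There is a resolving frame $(A,T)$ such that $T$ is a vector bundle.
\end{Prop}
\begin{proof}
By Proposition \ref{embed} and a shift, there is a resolving frame $(A,T)$ such that $T$ has Tor-amplitude in $[0,b]$ over $\OO_X$. We show how to lower $b$ when $b\geq1$.

The complex $T^\vee$ has Tor-amplitude in $[-b,0]$. Choose a line bundle $G$ such that all the sheaves $\cH^i(T^\vee)\otimes G$ are globally generated and have no higher cohomology. Then $H^i(T_\ast G)=H^0(X,\cH^i(T^\vee)\otimes G)$, which vanishes for $i>0$. Choose a finitely generated projective $A$-module $P$ and a morphism $P\to T_\ast G$ which is surjective on $H^0$. Let $\widetilde T=G\oplus T'$ be the reflection at $(G,P)$.

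In the triangle $T'^\vee\to P\otimes G^\vee\to T^\vee$ the second map is surjective on $\cH^0$. Passing to the derived fibres at closed points, we find that $T'^\vee$ has Tor-amplitude in $[-b+1,0]$. So $T'$ has Tor-amplitude in $[0,b-1]$. By \eqref{exc} we also have a triangle $\RHom_X(T',G)\to P\to T_\ast G$, so $\RHom_X(\widetilde T,G)$ has no cohomology in positive degrees.

We can therefore concatenate $\widetilde T$ and $(\C,G)$. The underlying complex $G\oplus T'\oplus G$ has Tor-amplitude in $[0,b-1]$. By \eqref{exc} we have $\delta_Gx\in G^\perp$ for all $x$. Lemmas \ref{concat} and \ref{reflect}(1) show that the new defect is $\delta_{\widetilde T}\delta_Gx\simeq\delta_T\delta_Gx=0$.
\end{proof}

\subsection{Proof of Theorem \ref{bundle}}
If $\dim X=1$, then $X=\mathbb{P}^1$ by \eqref{exc}, and we can take $\OO\oplus\OO(1)$. So we assume $\dim X\geq2$. Then for each vector bundle $T$ we have $\Ext^i_X(G,T)=0$ for $i=0,1$ and all sufficiently ample $G$, by Serre duality.

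We shall make a frame full at the price of a small defect, and then remove the defect by concatenation on both sides. We prepare one lemma for each step.
\begin{Lem}\label{rigid}
Let $(A,T)$ be a faithful frame. For all sufficiently ample $G$ there is a submodule $P\subset\Hom_X(T,G)$ satisfying the assumptions of Lemma \ref{reflect}(2).
\end{Lem}
\begin{proof}
Put $r=\operatorname{rank}T+\dim X$. If $T^\vee\otimes G$ is globally generated, then $r$ general elements $v_1,\ldots,v_r\in\Hom_X(T,G)$ generate it. We claim that for sufficiently ample $G$ and general $v_i$, the map
\[ \End_X(T)^r\to\Hom_X(T,G),\qquad(\varphi_i)\mapsto\sum_iv_i\varphi_i \]
is injective. This is an open condition, so we need only one example.

A non-zero endomorphism of $T$ is non-zero on a dense open set, and $\End_X(T)$ is finite dimensional. So we can choose disjoint finite sets $Z_1,\ldots,Z_r\subset X$, and linear forms $\lambda_z$ on the fibres $T(z)$, such that for each $i$ the only $\varphi$ with $\lambda_z\varphi(z)=0$ for all $z\in Z_i$ is $\varphi=0$. For sufficiently ample $G$, trivialized at these points, there is $v_i$ with value $\lambda_z$ at each $z\in Z_i$ and value $0$ on the other $Z_j$. This proves the claim.

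Now put $P=\sum_iv_iA$. If $P\varphi\subset P$, then $v_1\varphi=\sum_iv_ia_i$ with $a_i\in A$, and the claim gives $\varphi=a_1$.
\end{proof}

For a line bundle $G$ and a sufficiently ample line bundle $G^+$, let $N(G,G^+)=G^+\oplus G'$ be the reflection of $(\C,G)$ at $G^+$ and $P=\Hom_X(G,G^+)$. It is full by Lemma \ref{reflect}(2), and we have an exact sequence
\begin{equation}\label{euler}
0\to G\to DP\otimes G^+\to G'\to0.
\end{equation}
Its dual bundle is a full frame over the opposite algebra.
\begin{Lem}\label{N}
For $N=N(G,G^+)$ we have $\delta_Nx\in G^\perp$ for all $x\in\D$, and $\delta_{N^\vee}(G^\vee)=0$.
\end{Lem}
\begin{proof}
Put $B=\End_X(N)$. By \eqref{exc} and \eqref{euler} we have $\Ext^{>0}_X(G,N)=0$, and every map $G\to G'$ lifts to $DP\otimes G^+$. By the choice of $P$, it follows that every map $G\to N$ extends along the first map of \eqref{euler}. Thus applying $\Hom_X(-,N)$ to \eqref{euler} gives a projective resolution of the left $B$-module $\RHom_X(G,N)$. Tensoring this resolution with $N^\vee$ gives $G'^\vee\to P\otimes(G^+)^\vee$. Hence the evaluation map
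\[ N^\vee\lo_B\RHom_X(G,N)\to G^\vee \]
is an isomorphism. This map is the counit of $N^\vee$ at $G^\vee$, which proves the second assertion. Applying $\RG(X,x\lo-)$ to it gives the map $\RHom_X(G,N^\ast N_\ast x)\to\RHom_X(G,x)$, which proves the first.
\end{proof}

We can now complete the proof.
\begin{proof}[Proof of Theorem \ref{bundle}]
Let $(A,T)$ be as in Proposition \ref{vect}. Twisting by a line bundle, we may assume $H^{>0}(X,T)=0$. Let $\langle\OO\rangle\subset\D$ consist of the finite direct sums of shifts of $\OO=\OO_X$.

{\it Step 1: a faithful frame.} Glue $(A,T\oplus(A\otimes\OO))$ and $(\C,\OO)$ along $H=DA=\Hom_X(A\otimes\OO,\OO)$, where $\mu$ is zero on $T$ and is the evaluation on $A\otimes\OO$. The resulting frame $E_1=T\oplus(A\otimes\OO)\oplus\OO$ is faithful, and $H^{>0}(X,E_1)=0$. The map $\mu_x$ is the inclusion of the second summand of $T_\ast x\oplus(\RG(X,x)\otimes DA)$. So \eqref{square} gives
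\[ E_1^\ast E_{1\ast}x\simeq T^\ast T_\ast x\oplus(T_\ast x\otimes\OO)\oplus(\RG(X,x)\otimes\OO). \]
On the first summand the counit is that of $T$, which is an isomorphism. Therefore $\delta_{E_1}x\in\langle\OO\rangle$ for all $x$.

{\it Step 2: a full frame.} Choose $(G,P)$ for $E_1$ as in Lemma \ref{rigid}, with $G$ so ample that $\Ext^{>0}_X(E_1,G)=0$. In particular $H^{>0}(X,G)=0$. By Lemma \ref{reflect}, the reflection $E_2=G\oplus E_1'$ is full and $\delta_{E_2}x\in\langle\OO\rangle$ for all $x\in G^\perp$. The sequence $0\to E_1\to DP\otimes G\to E_1'\to0$ and \eqref{exc} give
\[ H^{>0}(X,E_2)=0,\qquad\Ext^{\geq2}_X(E_2,G)=0. \]

{\it Step 3: the first concatenation.} Let $N=N(G,G^+)$ with $G^+$ sufficiently ample. By \eqref{euler} we have $\Hom_X(N,E_2)=0$ and $H^{>0}(X,N)=0$, and also $\Ext^i_X(E_2,N)\simeq\Ext^{i+1}_X(E_2,G)=0$ for $i>0$. So the concatenation $E_3=E_2\oplus N$ is defined and full, and $H^{>0}(X,E_3)=0$. By Lemmas \ref{concat} and \ref{N}, we have $\delta_{E_3}x\simeq\delta_{E_2}\delta_Nx\in\langle\OO\rangle$ for all $x$.

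{\it Step 4: the second concatenation.} Let $N_0=N(\OO,\OO^+)$ with $\OO^+$ a sufficiently ample line bundle. By \eqref{euler} we have $\Hom_X(E_3,N_0^\vee)=\Hom_X(N_0,E_3^\vee)=0$, and
\[ \Ext^i_X(N_0^\vee,E_3)=H^i(X,N_0\otimes E_3)\simeq H^{i+1}(X,E_3)=0\qquad(i>0). \]
So the concatenation $E=N_0^\vee\oplus E_3$ is defined and full. Its defect $\delta_{N_0^\vee}\circ\delta_{E_3}$ vanishes, since $\delta_{N_0^\vee}$ kills $\langle\OO\rangle$ by Lemma \ref{N}.
\end{proof}

\section{Cones}
We now prove the main result.
\begin{Thm}\label{cone}
Let $X$ be a smooth connected complex projective variety of positive dimension. The following are equivalent.
\begin{enumerate}
\item[(i)] For some ample $L$, the ring $R(X,L)$ has an NCR.
\item[(ii)] For some ample $L$, the completion of $R(X,L)$ at the vertex has an NCR.
\item[(iii)] For all sufficiently ample $L$, the ring $R(X,L)$ has a reflexive NCR.
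\item[(iv)] $X$ has decomposable diagonal.
\end{enumerate}
\end{Thm}
The implication (iii)$\Rightarrow$(i) is trivial. We have (i)$\Rightarrow$(ii) because NCRs pass to localizations and completions \cite[Lemma 3.5]{DITV}.

\subsection{Proof of Theorem \ref{cone}, (iv)$\Rightarrow$(iii)}
\begin{proof}
Let $(A,E)$ be a full resolving frame, which exists by Theorem \ref{bundle}. By Fujita's vanishing theorem and Serre duality, every sufficiently ample $L$ satisfies
\[ \Ext^{>0}_X(E,E\otimes L^m)=0,\qquad\Hom_X(E,E\otimes L^{-m})=0\qquad\text{for all }m\geq1. \]
The ring $R=R(X,L)$ is a normal domain of dimension at least $2$, and the complement of the vertex in $\Spec R$ is a $\mathbb{G}_m$-bundle over $X$. The sections of the pull-back of $E$ form a finitely generated reflexive $R$-module $M=\bigoplus_{m\in\Z}H^0(X,E\otimes L^m)$, and
\[ \La:=\End_R(M)=\bigoplus_{m\geq0}\La_m,\qquad\La_m=\Hom_X(E,E\otimes L^m),\qquad\La_0=A. \]
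For $m\geq1$ we have $\La_m=E_\ast(E\otimes L^m)$. Since $E$ is resolving, $\La_m\lo_AE\simeq E\otimes L^m$. Applying $\RHom_X(E,-\otimes L^n)$ for $n\geq1$, we see that the multiplication
\begin{equation}\label{mult}
\La_m\lo_A\La_n\longrightarrow\La_{m+n}
\end{equation}
is an isomorphism. This is also true if $m=0$ or $n=0$. In particular $\La$ is the tensor algebra of $\La_1$ over $A$, so there is an exact sequence of $\La$-bimodules
\[ 0\to\La\otimes_A\La_1\otimes_A\La\to\La\otimes_A\La\to\La\to0. \]
By \eqref{mult}, its first two terms are $\La\lo_A\La_1\lo_A\La$ and $\La\lo_AA\lo_A\La$. The $A$-bimodules $\La_1$ and $A$ have finite projective dimension, because $A\otimes A^\op$ has finite global dimension. Hence $\La$ has finite projective dimension as a bimodule, and so it has finite global dimension.
\end{proof}

\subsection{Proof of Theorem \ref{cone}, (ii)$\Rightarrow$(iv)}
The following observation will be used again in the next section.
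\begin{Lem}\label{factor}
Let $\La=\End_R(M)$ be an NCR of a local normal domain $R$. Let $\pi\colon Y\to\Spec R$ be a proper morphism which is an isomorphism over a non-empty regular open subset $U$. Then there are $R$-linear functors
\[ \per Y\xrightarrow{\ \alpha\ }\per\La^\op\xrightarrow{\ \beta\ }\per U \]
such that $\beta\alpha(x)\simeq V\lo x|_U$, where $V\in\per U$ and $[V]$ is a unit of $K_0(U)$.
\end{Lem}
\begin{proof}
Let $\pi^\ast M$ be the underived pull-back, and put $M^\ast=\Hom_R(M,R)$. Define
\[ \alpha(x)=\RG(Y,\pi^\ast M\lo x),\qquad\beta(Q)=(M^\ast\lo_\La Q)|_U,\qquad V=(M^\ast\lo_\La M)|_U. \]
The complex $\alpha(x)$ of left $\La$-modules has bounded finitely generated cohomology, so it is perfect. The complexes $\beta(Q)$ and $V$ are bounded and coherent on a regular scheme, so they are perfect too. The formula for $\beta\alpha$ holds since $\pi$ is an isomorphism over $U$. At the generic point $\La$ is a matrix algebra with simple module $M$, so $V$ has rank $1$. Finally, elements of rank $0$ in $K_0(U)$ are nilpotent.
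\end{proof}

The next lemma is the $K$-theoretic form of a well-known argument for Chow groups \cite{BS,To}.
\begin{Lem}\label{fields}
If $K_0(X)\to K_0(X_F)$ is surjective for every field extension $F/\C$, then $X$ has decomposable diagonal.
\end{Lem}
\begin{proof}
Write $G_0$ for the Grothendieck group of coherent sheaves. We show by induction on dimension that $K_0(X)\otimes G_0(Z)\to G_0(X\times Z)$ is surjective for every irreducible variety $Z$. There is an exact sequence
\[ \bigoplus_{Z'}G_0(X\times Z')\to G_0(X\times Z)\to K_0(X_{\C(Z)})\to0, \]
where $Z'$ runs over the irreducible closed subvarieties other than $Z$. The assumption handles the right term and the induction hypothesis the left one. Now take $Z=X$.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iv)]
For a field extension $F/\C$, let $R_F$ be the completion of $R(X,L)\otimes F$ at the vertex. It is a local normal domain which is flat over $R_\C$. Let $Y_F$ be the base change to $R_F$ of the resolution $\Spec_X(\bigoplus_{m\geq0}L^m)$ of $\Spec R(X,L)$. It is regular, and the projection $Y_F\to X_F$ has the zero section $s\colon X_F\to Y_F$. The complement $U_F$ of the zero section is the punctured spectrum of $R_F$.

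Let $\La=\End_{R_\C}(M)$ be an NCR, and put $\La_F=\La\otimes_{R_\C}R_F=\End_{R_F}(M\otimes_{R_\C}R_F)$. Since $\La/\operatorname{rad}\La$ is a product of matrix algebras over $\C$, we have $\La_F/\operatorname{rad}\La_F=(\La/\operatorname{rad}\La)\otimes F$. Hence the simple and the indecomposable projective $\La_F$-modules are obtained from those of $\La$ by flat base change. In particular $\La_F$ is an NCR of $R_F$.

Apply Lemma \ref{factor} to $\La_F$. Let $I$ be the image of the ring homomorphism $K_0(U_\C)\to K_0(U_F)$. The classes of $\beta(Q)$ for projective $Q$ lie in $I$, and so do $[V]$ and $[V]^{-1}$. Therefore $[x|_{U_F}]\in I$ for every $x\in\per Y_F$. Now consider the localization sequence
\[ K_0(X_F)\xrightarrow{s_\ast}K_0(Y_F)\to K_0(U_F)\to0. \]
It first shows that $I=K_0(U_F)$. Moreover, $s^\ast$ is surjective and $s^\ast s_\ast$ is multiplication by $1-[L]$. So $s^\ast$ induces a surjection
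\[ K_0(U_F)\to K_0(X_F)/(1-[L]) \]
which is compatible with base change. Thus $K_0(X)\to K_0(X_F)$ is surjective modulo $1-[L]$. As $1-[L]$ is nilpotent, it is surjective, and Lemma \ref{fields} applies.
\end{proof}

\subsection{Consequences and examples}
\begin{Cor}\label{examples}
\begin{enumerate}
\item If $X$ is paved by affine spaces, then the conditions in Theorem \ref{cone} hold.
\item If the conditions hold, then $K_0(X)$ is free of finite rank and $\Pic X$ is torsion-free.
\item If $X$ is a surface, then they hold if and only if $\CH_0(X)=\Z$ and $\Pic X$ is torsion-free.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) The closures of the cells generate $K_0(X_F)$ for every $F$, so Lemma \ref{fields} applies.

(2) If $[\OO_\Delta]=\sum_iu_i\boxtimes s_i$, then $x=\sum_i\chi(xu_i)s_i$ for all $x\in K_0(X)$, where $\chi$ is the Euler characteristic. So $K_0(X)$ is finitely generated and torsion-free. If $G$ is a torsion line bundle, then $t=[G]-1$ is nilpotent and $(1+t)^n=1$ for some $n\geq1$. So $t$ is torsion, hence zero, and $G=\det t$ is trivial.

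(3) On a surface $\CH_0(X)$ embeds in $K_0(X)$, and its degree zero part is divisible. So the `only if' part follows from (2). Conversely, $\CH_0(X)=\Z$ implies $p_g=q=0$. Hence $\Pic X_F=\Pic X=H^2(X,\Z)$ for all $F$, and $H^\ast(X,\Z)$ is torsion-free by Poincar\'e duality. A surface with torsion-free cohomology and $\CH_0(X)=\Z$ satisfies $\CH_0(X_F)=\Z$ for all $F$ \cite[Section 1]{ACP}. Thus $K_0(X)\to K_0(X_F)$ is surjective, and Lemma \ref{fields} applies.
\end{proof}

\begin{Ex}
\begin{enumerate}
\item By the Bia{\l}ynicki-Birula decomposition, Corollary \ref{examples}(1) applies whenever a torus acts on $X$ with finitely many fixed points. For each ample $L$, all high Veronese subrings of $R(X,L)$ then have reflexive NCRs.
\item The Barlow surface is simply connected and has $\CH_0=\Z$ \cite{Ba}. So its sufficiently ample cones have reflexive NCRs.
\item No cone over an Enriques surface has an NCR, as the canonical bundle has order $2$. Yet $H^{>0}(X,L^m)=0$ for all $m\geq0$, so these cones have rational singularities.
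\end{enumerate}
\end{Ex}

\section{Complete intersections}
\subsection{An obstruction from differential forms}
We now apply Hochschild homology, instead of $K_0$, to Lemma \ref{factor}.
\begin{Thm}\label{forms}
Let $Z=\Spec S$ be a normal complex variety with smooth locus $U$, and let $\pi\colon Y\to Z$ be a projective resolution which is an isomorphism over $U$. Suppose that $R=\widehat\OO_{Z,z}$ has an NCR for a closed point $z$. Then, after shrinking $Z$ around $z$, the restriction
\[ \RG(Y,\Om^p_Y)\longrightarrow\RG(U,\Om^p_U) \]
factors through $\tau^{\leq p}\RG(U,\Om^p_U)$ in $D(S)$ for every $p$.
\end{Thm}
\begin{proof}
We use the following standard facts on Hochschild homology $\HH$ over $\C$; see \cite{Ke,Lo}.
\begin{itemize}
\item $\HH$ is a symmetric monoidal Morita invariant of dg categories. So an $S$-linear functor induces a morphism of $\HH(S)$-modules, and in particular a morphism in $D(S)$.
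\item Let $W$ be a Noetherian separated $\C$-scheme. Tensoring with $V\in\per W$ acts on $\HH(W)=\HH(\per W)$ as multiplication by the image of $[V]$ under a ring homomorphism $K_0(W)\to\HH_0(W)$.
\item Zariski descent and the map $b_0\otimes\cdots\otimes b_p\mapsto\frac1{p!}b_0\,db_1\cdots db_p$ give a $\Gamma(W,\OO_W)$-linear morphism $\HH(W)\to\bigoplus_p\RG(W,\Om^p_{W/\C})[p]$. It commutes with pull-backs, and is an isomorphism if $W$ is a smooth variety.
\end{itemize}
Let $\La$ be an NCR of $R$, and let $\widehat U=U\times_Z\Spec R$, which is regular. Apply Lemma \ref{factor} to $Y\times_Z\Spec R$ and $\widehat U$. As $[V]$ is a unit, the pull-back $\HH(Y)\to\HH(\widehat U)$ factors in $D(S)$ through $\HH(\La^\op)$. The latter has no cohomology in positive degrees, since $\La$ is an ordinary ring.

The universal derivation of $S$ extends by continuity to a derivation $R\to\Om^1_S\otimes_SR$. This gives maps $\Om^p_{\widehat U/\C}\to\Om^p_U\otimes\OO_{\widehat U}$. By flat base change we obtain a composite
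\[ \RG(Y,\Om^p_Y)[p]\to\HH(Y)\to\HH(\widehat U)\to\RG(U,\Om^p_U)[p]\otimes_SR, \]
which is the map induced by restriction. It factors through a complex in degrees $\leq0$. Therefore the morphism
\[ \rho\colon\RG(Y,\Om^p_Y)\to Q:=\tau^{>p}\RG(U,\Om^p_U) \]
vanishes after composition with $Q\to Q\otimes_SR$. Its source has bounded finitely generated cohomology, $Q$ is bounded, and $R$ is flat. So this means that $\rho\otimes1=0$ in $\Hom_{D(S)}(\RG(Y,\Om^p_Y),Q)\otimes_SR$. Since $R$ is faithfully flat over $\OO_{Z,z}$, the morphism $\rho$ vanishes on a neighbourhood of $z$, which is the assertion.
\end{proof}

For cones this restricts the line bundle.
\begin{Cor}\label{bott}
If the completion of $R(X,L)$ has an NCR, then $H^q(X,\Om^p_X\otimes L^m)=0$ for all $q>p$ and $m\geq0$.
\end{Cor}
\begin{proof}
If the cone is smooth, then $(X,L)=(\mathbb{P}^n,\OO(1))$ and the assertion is Bott's formula. Otherwise apply Theorem \ref{forms} to $Y=\Spec_X(\bigoplus_{m\geq0}L^m)$. For $q>p$ the map $H^q(Y,\Om^p_Y)\to H^q(U,\Om^p_U)$ is zero, as its source is supported at the vertex. For the projection $\sigma\colon U\to X$, the sequence $0\to\sigma^\ast\Om_X^p\to\Om^p_U\to\sigma^\ast\Om^{p-1}_X\to0$ gives in degree $m$ an exact sequence
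\[ H^{q-1}(X,\Om^{p-1}_X\otimes L^m)\to H^q(X,\Om^p_X\otimes L^m)\to H^q(U,\Om^p_U). \]
For $m\geq0$ the second map factors through $H^q(Y,\Om^p_Y)$, so it is zero. We conclude by induction on $p$.
\end{proof}
For example, a smooth surface $X\subset\mathbb{P}^2\times\mathbb{P}^1$ of bidegree $(4,1)$ is rational, so it satisfies the conditions in Theorem \ref{cone}. But $L=\OO(1,1)$ has $H^1(X,L)=H^2(\mathbb{P}^2\times\mathbb{P}^1,\OO(-3,0))\neq0$, so $R(X,L)$ has no NCR.

\subsection{Higher rational singularities}
Let $Z$ be a local complete intersection of dimension $d$ and codimension $r$ in a smooth variety $W$ of dimension $n$. Let $\underline\Om^p_Z$ be the graded pieces of its Du Bois complex. Recall that $Z$ is {\it $k$-Du Bois} if $\Om^p_Z\simeq\underline\Om^p_Z$ canonically for all $p\leq k$. It is {\it $k$-rational} if $\Om^p_Z\simeq\mathrm{R}\pi_\ast\Om^p_Y(\log E)$ canonically for all $p\leq k$, where $\pi$ is a log resolution which is an isomorphism over the smooth locus and $E$ is the reduced preimage of the singular locus.

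The local cohomology sheaf $\cH=\cH^r_Z(\OO_W)$ is a mixed Hodge module with $F_{-1}\cH=0$. Let $\cH'\subset\cH$ be its lowest weight piece, and let $E_\bullet\cH$ be the filtration by order of annihilation by the ideal of $Z$. We write $\ta(Z)$ for the minimal exponent. We use the following results.
\begin{enumerate}
\item[(a)] If $Z$ is $(p-1)$-Du Bois, then the Grothendieck dual of $\Om^p_Z\to\underline\Om^p_Z$ is injective on cohomology sheaves \cite[Theorem A]{MP2}. There is no assumption for $p=0$.
\item[(b)] If $Z$ is $k$-Du Bois, then $F_k\cH=E_k\cH$ \cite[Theorem F]{MP1}.
\item[(c)] The conditions that $Z$ is $k$-rational, that $\ta(Z)>k+r$, and that $F_k\cH'=E_k\cH$ are equivalent. They imply that the singular locus has codimension at least $2k+2$ \cite[Theorems 1.1 and 1.4, Corollary 1.3]{CDM}.
\item[(d)] Put $I\Om^p_Z=\gr^F_{-p}\DR(\mathrm{IC}_Z)[p-d]$. There is a morphism $\underline\Om^p_Z\to I\Om^p_Z$, invertible on the smooth locus, whose Grothendieck dual is a shift of $\gr^F_{p-n}\DR(\cH')\to\gr^F_{p-n}\DR(\cH)$; see \cite[Section 2]{CDM}. By the decomposition theorem \cite{Sa1}, $I\Om^p_Z$ is a direct summand of $\mathrm{R}\pi_\ast\Om^p_Y$ for every projective resolution $\pi$.
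\end{enumerate}
The way we use a splitting below is modelled on Kov\'acs' criterion for rational singularities \cite{Ko}.

\begin{Thm}\label{lci}
Let $Z$ be a normal local complete intersection, and suppose that $\widehat\OO_{Z,z}$ has an NCR. Then $Z$ is $k$-rational near $z$ if and only if its singular locus $\Sigma$ has codimension at least $2k+2$ near $z$.
\end{Thm}
\begin{proof}
The `only if' part is in (c). For the converse, we shrink $Z$ so that it is affine, $\Sigma$ has codimension $c\geq2k+2$, and the conclusion of Theorem \ref{forms} holds. Let $0\leq p\leq k$.

Let $J$ be the conormal bundle of $Z$. The complex of vector bundles
\[ 0\to\operatorname{Sym}^pJ\to\cdots\to J\otimes\Om^{p-1}_W|_Z\to\Om^p_W|_Z \]
has length $p$ and cokernel $\Om^p_Z$, and it is a resolution outside $\Sigma$. Since $Z$ is Cohen--Macaulay, the acyclicity lemma shows that it is a resolution everywhere. Hence $H^i_\Sigma(\Om^p_Z)=0$ for $i<c-p$. As $c-p\geq p+2$, we get $\tau^{\leq p}\RG(U,\Om^p_U)=\Gamma(Z,\Om^p_Z)$.

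Thus Theorem \ref{forms} gives a morphism $\mathrm{R}\pi_\ast\Om^p_Y\to\Om^p_Z$ which is invertible on $U$. With (d) we obtain a composite
\[ \Om^p_Z\to\underline\Om^p_Z\to I\Om^p_Z\to\mathrm{R}\pi_\ast\Om^p_Y\to\Om^p_Z. \]
It is invertible on $U$, hence invertible, since $\Om^p_Z$ is the direct image of $\Om^p_U$.

In particular the dual of the first map is surjective on cohomology sheaves. By (a) and induction on $p$, the first map is an isomorphism, so $Z$ is $k$-Du Bois. It follows that the second map has a left inverse. By (d), the map $\gr^F_{p-n}\DR(\cH')\to\gr^F_{p-n}\DR(\cH)$ is then surjective on cohomology sheaves.

Put $\mathcal{N}=\cH/\cH'$. The graded de Rham complexes lie in degrees $\leq0$, so the zeroth cohomology of $\gr^F_{p-n}\DR(\mathcal{N})$ vanishes. This says that
\[ \Om^{n-1}_W\otimes\gr^F_{p-1}\mathcal{N}\to\Om^n_W\otimes\gr^F_p\mathcal{N} \]
is surjective for $0\leq p\leq k$. Starting from $F_{-1}\mathcal{N}=0$, we deduce $F_k\mathcal{N}=0$. So $F_k\cH'=F_k\cH=E_k\cH$ by (b), and $Z$ is $k$-rational by (c).
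\end{proof}

\subsection{Isolated singularities}
\begin{Thm}\label{ADE}
Let $R=\C[[x_1,\ldots,x_n]]/(f_1,\ldots,f_r)$ be a non-regular isolated complete intersection singularity of even dimension $d\geq2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $R$ has an NCR.
\item[(ii)] $\refl R\simeq\refl\La$ for a Noetherian ring $\La$ of finite global dimension.
\item[(iii)] $R$ is a simple hypersurface singularity, that is, of type $A$, $D$ or $E$.
\end{enumerate}
\end{Thm}
\begin{proof}
As recalled in the introduction, (ii) says that $R$ has a reflexive NCR, so (ii)$\Rightarrow$(i). A simple singularity has finitely many indecomposable maximal Cohen--Macaulay modules \cite{Kn}, and the endomorphism ring of their sum has finite global dimension \cite{Le}. This gives (iii)$\Rightarrow$(ii).

Assume (i). We may suppose that $n=d+r$ is the embedding dimension and, by finite determinacy, that the $f_i$ are polynomials. They define a variety $Z$ near the origin. Theorem \ref{lci} with $k=d/2-1$ and (c) give
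\[ \ta(Z)>d/2-1+r. \]
At a singular point $z$ one always has $\ta(Z)\leq n-\frac12\dim T_zZ$ \cite[Remark 4.21]{CDMO}, and here this bound is $(d+r)/2$. Hence $r=1$, and $f=f_1$ satisfies $\ta(f)>(n-1)/2$.

By the splitting lemma, $f$ is analytically equivalent to $g(y_1,\ldots,y_c)+y_{c+1}^2+\cdots+y_n^2$, where $g$ has multiplicity at least $3$. The minimal exponent is additive for sums in separate variables \cite{Sa2}. For a singular hypersurface it is at most the number of variables divided by the multiplicity \cite[Theorem E]{MP3}. Therefore
\[ \frac{n-1}2<\ta(f)\leq\frac c3+\frac{n-c}2, \]
which forces $c\leq2$. So $f$ is equivalent to $h(y_1,y_2,y_3)+y_4^2+\cdots+y_n^2$ with $\ta(h)=\ta(f)-(n-3)/2>1$. By (c) the surface $h=0$ has a rational singularity. It is thus a rational double point, and $f$ is simple.
\end{proof}

For an isolated hypersurface singularity of odd dimension $d\geq3$, Theorem \ref{lci} gives the necessary condition $\ta(f)>(d-1)/2$. We do not know whether the obstructions in this paper are the only ones.
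\begin{Qs}\label{open}
Suppose that $X$ has decomposable diagonal and that $L$ satisfies the vanishing in Corollary \ref{bott}. Does $R(X,L)$ have an NCR? Does every complete isolated hypersurface singularity of odd dimension $d\geq3$ with $\ta(f)>(d-1)/2$ have one?
\end{Qs}

\begin{thebibliography}{CDMO}
\bibitem[ACP]{ACP} A. Auel, J.-L. Colliot-Th\'el\`ene, and R. Parimala, {\it Universal unramified cohomology of cubic fourfolds containing a plane}, in: Brauer groups and obstruction problems, Progr. Math. 320, 2017.
\bibitem[Ba]{Ba} R. Barlow, {\it Rational equivalence of zero cycles for some more surfaces with $p_g=0$}, Invent. Math. 79 (1985).
\bibitem[BS]{BS} S. Bloch and V. Srinivas, {\it Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[CDM]{CDM} Q. Chen, B. Dirks, and M. Musta\c{t}\u{a}, {\it The minimal exponent and $k$-rationality for local complete intersections}, arXiv:2212.01898.
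\bibitem[CDMO]{CDMO} Q. Chen, B. Dirks, M. Musta\c{t}\u{a}, and S. Olano, {\it $V$-filtrations and minimal exponents for local complete intersections}, J. Reine Angew. Math. 811 (2024).
\bibitem[Da]{Da} H. Dao, {\it Remarks on non-commutative crepant resolutions of complete intersections}, Adv. Math. 224 (2010).
\bibitem[DITV]{DITV} H. Dao, O. Iyama, R. Takahashi, and C. Vial, {\it Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. 9 (2015), arXiv:1205.4486.
\bibitem[Ef]{Ef} A. I. Efimov, {\it Wall finiteness obstruction for DG categories}, preprint, 2023.
\bibitem[FL]{FL} R. Friedman and R. Laza, {\it Higher Du Bois and higher rational singularities}, arXiv:2205.04729.
\bibitem[Ha]{Ha} N. Hanihara, {\it Reflexive modules and Auslander-type conditions}, arXiv preprint, 2024.
\bibitem[HN]{HN} N. Hanihara and Y. Nakajima, {\it Non-commutative crepant resolutions via higher rank vector bundles}, arXiv:2611.35649.
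\bibitem[IR]{IR} O. Iyama and I. Reiten, {\it Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras}, Amer. J. Math. 130 (2008).
\bibitem[Ke]{Ke} B. Keller, {\it On the cyclic homology of ringed spaces and schemes}, Doc. Math. 3 (1998).
\bibitem[Kn]{Kn} H. Kn\"orrer, {\it Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).
\bibitem[Ko]{Ko} S. J. Kov\'acs, {\it A characterization of rational singularities}, Duke Math. J. 102 (2000).
\bibitem[Le]{Le} G. J. Leuschke, {\it Endomorphism rings of finite global dimension}, Canad. J. Math. 59 (2007).
\bibitem[Lo]{Lo} J.-L. Loday, {\it Cyclic homology}, 2nd ed., Springer, 1998.
\bibitem[MP1]{MP1} M. Musta\c{t}\u{a} and M. Popa, {\it Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi 10 (2022).
\bibitem[MP2]{MP2} M. Musta\c{t}\u{a} and M. Popa, {\it On $k$-rational and $k$-Du Bois local complete intersections}, arXiv:2207.08743.
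\bibitem[MP3]{MP3} M. Musta\c{t}\u{a} and M. Popa, {\it Hodge ideals for $\mathbb{Q}$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020).
\bibitem[Or]{Or} D. Orlov, {\it Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).
\bibitem[Sa1]{Sa1} M. Saito, {\it Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).
\bibitem[Sa2]{Sa2} M. Saito, {\it On microlocal $b$-function}, Bull. Soc. Math. France 122 (1994).
\bibitem[\v{S}V]{SpV} \v{S}. \v{S}penko and M. Van den Bergh, {\it Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017).
\bibitem[SV]{SV} J. T. Stafford and M. Van den Bergh, {\it Noncommutative resolutions and rational singularities}, Michigan Math. J. 57 (2008).
\bibitem[Th]{Th} R. W. Thomason, {\it The classification of triangulated subcategories}, Compositio Math. 105 (1997).
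\bibitem[To]{To} B. Totaro, {\it The motive of a classifying space}, Geom. Topol. 20 (2016).
\bibitem[VdB]{VdB} M. Van den Bergh, {\it Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.
\end{thebibliography}

\end{document}
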